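# Cover times of transitive graphs: a spectral formula and Gumbel fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Laplacian spectrum of a finite vertex-transitive graph determines its cover time, through an explicit formula that is asymptotically exact whenever the cover time is concentrated. We then prove that the cover time has Gumbel fluctuations whenever the ratio of hitting time to relaxation time grows faster than every power of $\log n$, and we compute the scale of the fluctuations from the spectrum. Both results allow arbitrary degrees and edge weights and assume nothing about local geometry. They include graphs on which the coupon-collector picture predicts both the wrong leading order and the wrong scale.

## 1. Introduction

### 1.1 Results

A *transitive chain* is an irreducible continuous-time Markov chain on a set $\mathcal X$ of size $n\ge2$ whose jump rates are symmetric and invariant under a group acting transitively on $\mathcal X$. The main example is simple random walk on a connected vertex-transitive graph. Let $\tau$ be the cover time. Its law does not depend on the starting point.

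Let $-\Delta$ be the generator and let $0=\lambda_0<\lambda_1\le\dots\le\lambda_{n-1}$ be the eigenvalues of $\Delta$. Put
$$H_k=\sum_{j=1}^k\frac1{\lambda_j},\qquad H=H_{n-1},\qquad t_{\rm rel}=\frac1{\lambda_1}.$$
The number $H$ is the mean hitting time of a point from the uniform distribution [2]. Define
$$S=\max\Big\{\sum_{j\ge1}\frac{z_j}{\sqrt{\lambda_j}}\ :\ \sum_{j=1}^k z_j^2\le\log(k+1)\ \text{ for all }k\Big\},\qquad \sigma^2=\max_{k\ge1}\frac{H_k}{\log(k+1)}.$$

**Theorem 1.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that every transitive chain satisfies*
$$\mathbb E\,|\tau-S^2|\le\varepsilon S^2+C_\varepsilon H .$$

Since $\mathbb E\tau\ge H$ and $S^2\ge H\log2$, the ratio $\mathbb E\tau/S^2$ always lies between two absolute constants. Moreover, $\tau/S^2\to1$ along every sequence with $H=o(\mathbb E\tau)$. By Aldous [1], these are exactly the sequences along which $\tau$ is concentrated.

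**Theorem 2.** *Consider a sequence of transitive chains with $n\to\infty$ and*
$$\frac{\log(H/t_{\rm rel})}{\log\log n}\longrightarrow\infty. \tag{1.1}$$
*Define $t_n$ by $\mathbb P(\tau\le t_n)=1/e$. Then $t_n\sim S^2$, and for every $y\in\mathbb R$,*
$$\mathbb P(\tau\le t_n+y\,\sigma S)\longrightarrow \exp(-e^{-y}).$$

Both constants have a closed form. Let $\Theta$ be the least concave majorant of the points $(\log(k+1),H_k)$, $0\le k<n$. Then
$$S=\int_0^{\log n}\sqrt{\Theta'(x)}\,dx,\qquad \sigma^2=\Theta'(0). \tag{1.2}$$
Indeed, let $s_j$ be the slope of $\Theta$ on $[\log j,\log(j+1)]$. The choice $z_j=(\lambda_js_j)^{-1/2}$ is feasible and attains the integral. For the reverse inequality, use $2z_j/\sqrt{\lambda_j}\le z_j^2\sqrt{s_j}+1/(\lambda_j\sqrt{s_j})$ and sum by parts.

### 1.2 Previous work and what is new

*Leading order.* Ding, Lee and Peres [11] expressed the cover time of any graph, up to constant factors, through the expected maximum of its Gaussian free field. Ding [10] and Zhai [21] made this relation asymptotically exact. These results leave the Gaussian maximum to be evaluated. Explicit asymptotics were known where Matthews' bounds [18] match and for particular families, notably the two-dimensional torus [8]. Hermon [14] characterized concentration of $\tau$ on transitive graphs using the spectral gap. Theorem 1 gives the leading order for all transitive chains with a concentrated cover time.

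*Fluctuations.* Belius [3] proved the Gumbel law for $(\mathbb Z/N\mathbb Z)^d$, $d\ge3$, as conjectured by Aldous and Fill, and suggested that it should extend to many other graphs. Prata [20] obtained extensions under additional hypotheses. The strongest general result I know is that of Berestycki, Hermon and Teyssier [4]. For vertex-transitive graphs of *bounded degree*, with diameter $D$ and maximal hitting time $t_{\rm hit}$, they show that $\tau/t_{\rm hit}-\log n$ converges to the Gumbel law if and only if $D^2\log n=o(n)$. In these results the last uncovered vertices are asymptotically independent and the scale is $H$.

In two dimensions, randomly shifted Gumbel limits were recently obtained by Louidor and Saglietti [16], Zhou [22], and Dembo, Rosen and Zeitouni [9].

Theorem 2 needs no hypothesis on degrees or local structure. In this generality the hitting times of different vertices can be so strongly dependent that the scale $\sigma S$ is much larger than $H$. The limit is Gumbel nevertheless.

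*Limitations.* Some hypothesis like (1.1) is needed: on the two-dimensional torus $H/t_{\rm rel}\asymp\log n$, and a random shift appears [22]. Theorem 2 does not treat ratios $H/t_{\rm rel}$ of polylogarithmic size, and it determines the centering only to first order. For bounded degree, [4] therefore remains sharper.

### 1.3 Examples

1. For simple random walk on a transitive graph of degree $d$, we have $t_{\rm rel}\le2dD^2$ [15, Theorem 13.26] and $H\ge(n-1)/2$. So Theorem 2 applies whenever $n/(dD^2)$ exceeds every power of $\log n$. It also applies to transitive expanders of any degree.

2. By (1.2) and the equality case of Cauchy–Schwarz, $\mathbb E\tau\sim H\log n$ holds if and only if $H_k/H\le\log(k+1)/\log n+o(1)$ uniformly in $k$. On $(\mathbb Z/N\mathbb Z)^2$ this recovers $\tau\sim\frac4\pi N^2(\log N)^2$, the theorem of [8].

3. Take the Cartesian product of $(\mathbb Z/N\mathbb Z)^3$ with a complete graph on $\lceil N^{3\alpha}\rceil$ vertices, with unit edge rates. The torus eigenvalues contribute $(g+o(1))N^3$ to $H$, where $g\approx0.253$. The other eigenvalues contribute $(1+o(1))N^3$. For $\alpha>1/g$,
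$$S^2\sim(\sqrt g+\sqrt\alpha)^2N^3\log N^3,\qquad \sigma S\sim(g+\sqrt{\alpha g})N^3 .$$
Thus $\tau$ is smaller than $H\log n$ by a constant factor, and it has Gumbel fluctuations on a scale larger than $H$.

### 1.4 Method

The main geometric observation (Lemma 3) is that the Green function of every transitive chain is approximately hierarchical at each scale that carries variance. This explains why (1.2) resembles the ground state of Derrida's generalized random energy model [5].

For Theorem 2 we first find the decay rate of the tail of the free field maximum, up to powers of $\log n$. An isomorphism theorem transfers this to the expected number of uncovered clusters. The logarithm of that expectation is almost convex, which removes the remaining errors.

Poissonization of the walk follows the spirit of [3]. The comparison of uncovered points with extremes of the free field uses an idea from [7].

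## 2. Green functions and their geometry

Rescale time so that $H=1$. Then $\lambda_j\ge j$. The letters $c,C$ denote positive absolute constants. We use the inequalities of Slepian and Sudakov–Fernique, Gaussian isoperimetry, and Harris' inequality for Poisson processes.

Let $\pi$ be the uniform measure and let $(f_j)$ be an orthonormal eigenbasis of $L^2(\pi)$. Kernels are taken relative to $\pi$, so $F(\Delta)(x,y)=\sum_jF(\lambda_j)f_j(x)f_j(y)$. By transitivity, every diagonal entry equals $\operatorname{tr}F(\Delta)$. If $F\ge0$, the trace therefore bounds all entries in absolute value. In particular,
$$e^{-s\Delta}(x,y)\le\operatorname{tr}e^{-s\Delta}\le1+1/s. \tag{2.1}$$

If $a_j\ge0$ and $\sum_{j=1}^ka_j\le\log(k+1)$ for all $k$, summation by parts gives
$$\sum_{j\ge1}a_j\frac{2^i}{\lambda_j+2^i}\le\sum_{j\ge1}\frac1j\cdot\frac{2^i}{j+2^i}\le1+i\log2. \tag{2.2}$$

For $i\ge0$ let $G_i=(\Delta+2^i)^{-1}$, the Green function of the chain killed at rate $2^i$. Its diagonal entries are at most $2$. Hence
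$$\int G_i(x,y)\,\pi(dy)=2^{-i},\qquad G_i(x,z)\ge\tfrac12G_i(x,y)G_i(y,z), \tag{2.3}$$
where the inequality follows from the strong Markov property at the hitting time of $y$.

The kernel $\Gamma_i=G_i-G_{i+1}=2^iG_iG_{i+1}$ is positive definite and has nonnegative entries. Its trace
$$w_i=\sum_{j\ge0}\frac{2^i}{(\lambda_j+2^i)(\lambda_j+2^{i+1})}$$
satisfies $w_i\le n2^{-i}$ and $\frac12\le w_{i+1}/w_i\le2$. Define invariant metrics $d_0\le d_1\le\cdots$ by
$$d_i(x,y)^2=\sum_{k=0}^i\big(w_k-\Gamma_k(x,y)\big),$$
and let $B_i(x,r)$ denote their closed balls.

**Lemma 3.** *Let $0<r\le1$.*

(a) $\pi(B_i(x,r))\ge2^{-i-4}r^2$.

(b) *Suppose $w_i\ge\delta$ and $r^2\le\delta/2$. Then $\pi(B_i(x,r))\le2^{1-i}/\delta$. Moreover, for $k\le i$ and $\kappa>0$,*
$$\pi\big\{x':\ G_k>\kappa\text{ somewhere on }B_i(x,r)\times B_i(x',r)\big\}\le\frac{2^{4-k}}{\delta^2\kappa}.$$

*Proof.* (a) For the chain $X$ started at $x$,
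$$\mathbb E\,d_i(x,X_s)^2=\sum_{j\ge1}(1-e^{-s\lambda_j})\Big(\frac1{\lambda_j+1}-\frac1{\lambda_j+2^{i+1}}\Big)\le2^{i+1}s.$$
Take $s=2^{-i-2}r^2$. Then $X_s\in B_i(x,r)$ with probability at least $1/2$. By (2.1), the ball has measure at least $s/4$.

(b) On $B_i(x,r)$ we have $G_k(x,\cdot)\ge\Gamma_i(x,\cdot)\ge\delta/2$ for all $k\le i$. If $x'$ belongs to the displayed set, (2.3) gives $G_k(x,x')\ge\delta^2\kappa/16$. Both bounds now follow from Markov's inequality and (2.3). ∎

## 3. Proof of Theorem 1

Let $\eta=\sum_{j\ge1}g_jf_j/\sqrt{\lambda_j}$, with independent standard normals $g_j$, and let $M=\mathbb E\max\eta$. The variance of $\eta(x)-\eta(y)$ is the commute time between $x$ and $y$, and is at most $4$. Zhai's theorem [21, Theorem 1.1], which holds for weighted networks, gives in this normalization
$$\mathbb E\,|\tau-M^2/2|\le C(M+1).$$
It therefore suffices to prove $|M-\sqrt2S|\le C\varepsilon S+C_\varepsilon$ for $0<\varepsilon<1/10$.

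### 3.1 Upper bound

Let $x^*$ be the maximizer of $\eta$. Let $\mu_j$ be the average of $\mathbb E[g_kf_k(x^*)]$ over those $k$ with $\lambda_k=\lambda_j$. Then $M=\sum_j\mu_j/\sqrt{\lambda_j}$.

Fix $s>0$, and put $c_j=\mu_je^{-s\lambda_j}$ and $\zeta=\sum_jc_jg_jf_j$. Since $c_j$ depends only on $\lambda_j$, each $\zeta(x)$ has variance $|c|^2$. For $\theta>0$, Jensen's inequality and (2.1) give
$$\exp\big(\theta\max e^{-s\Delta}\zeta\big)\le(1+1/s)\int e^{\theta\zeta}\,d\pi .$$
Taking expectations and optimizing over $\theta$ yields $\mathbb E\max e^{-s\Delta}\zeta\le|c|\sqrt{2\log(1+1/s)}$. On the other hand, $\mathbb E(e^{-s\Delta}\zeta)(x^*)=|c|^2$. Therefore
$$\sum_j\mu_j^2e^{-2s\lambda_j}\le2\log(1+1/s)\qquad(s>0). \tag{3.1}$$

Call $j$ *regular* if $\lambda_j\le j^{1+\varepsilon}$. There are at most $2^{(i+1)/(1+\varepsilon)}$ irregular indices with $\lambda_j\in[2^i,2^{i+1})$. By (3.1) with $s=2^{-i}$, their $\mu_j^2$ sum to at most $C(i+1)$. By Cauchy–Schwarz and summation over $i\ge0$, the irregular indices contribute at most $C_\varepsilon$ to $M$.

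Next, (3.1) with $s=\varepsilon k^{-1-\varepsilon}$ gives
$$\sum_{j\le k,\ j\text{ regular}}\mu_j^2\le2e^{3\varepsilon}\log(k+1)+C_\varepsilon .$$
Removing the first $C_\varepsilon$ of mass, write $\mu_j^2=a_j+a_j'$ for regular $j$, with nonnegative terms satisfying $\sum a'_j\le C_\varepsilon$ and $\sum_{j\le k}a_j\le2e^{3\varepsilon}\log(k+1)$. Apply the definition of $S$ to $\sqrt{a_j}$ and Cauchy–Schwarz to $\sqrt{a_j'}$. This gives $M\le\sqrt2e^{3\varepsilon/2}S+C_\varepsilon$.

### 3.2 Lower bound

**From eigenvalues to scales.** Let $z$ attain the maximum defining $S$. Put $\omega_{-1,j}=1/(\lambda_j+1)$ and
$$\omega_{ij}=\frac{2^{i+1}}{\lambda_j+2^{i+1}}-\frac{2^i}{\lambda_j+2^i}\quad(i\ge0),\qquad a_i=\sum_j\omega_{ij}z_j^2 .$$
Then $\sum_i\omega_{ij}=1$, and $\sum_j\omega_{ij}/\lambda_j\le w_i$ for $i\ge0$. By (2.2), $\sum_{k\le i}a_k\le(i+3)\log2$. Cauchy–Schwarz gives $S\le C+\sum_{i\ge0}\sqrt{a_iw_i}$.

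Let $\bar\imath$ be large in terms of $\varepsilon$, and consider the finite set $I=\{i\ge\bar\imath:w_i\ge i^{-6}\}$. The terms outside $I$ sum to at most $C_\varepsilon$, so we may assume $I\neq\emptyset$.

Set $i_0=0$ and $i_1=\min I$. Let $i_{l+1}$ be the first element of $I$ that is at least $(1+\varepsilon)i_l$. This produces $i_1<\dots<i_p$ with $l\le C\varepsilon^{-1}\log i_l$. Put $i_{p+1}=\infty$ and
$$W_l=\sum_{i_l\le i<i_{l+1}}w_i,\qquad A_l=\sum_{i\in I\cap[i_l,i_{l+1})}a_i .$$
Since $I\cap[i_l,i_{l+1})\subset[i_l,(1+\varepsilon)i_l)$, we obtain
$$S\le C_\varepsilon+\sum_l\sqrt{A_lW_l},\qquad \sum_{k\le l}A_k\le\big((1+\varepsilon)i_l+3\big)\log2. \tag{3.2}$$

**A tree inside $\mathcal X$.** Let $\delta_l=i_l^{-6}$. A node of generation $l\ge1$ will be a point $x$, with *region* $B_{i_l}(x,i_l^{-5})$ and *enlarged region* $B_{i_l}(x,\sqrt{\delta_l/2})$. The root has region $\mathcal X$.

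Choose the children of each node of generation $l-1$ greedily in its region, requiring $G_{i_l}\le\varepsilon\delta_l$ between the enlarged regions of distinct children. Lemma 3(a) bounds the available measure from below, and Lemma 3(b) bounds the measure excluded by each choice. So every such node can be given $2^{q_l}$ children, where $q_l$ is an integer with $q_l\ge i_l-i_{l-1}-C\log i_l$. For large $\bar\imath$,
$$Q_l:=q_1+\dots+q_l\ge(1-\varepsilon)i_l .$$
All descendants of a node lie in its enlarged region, because $\sum_{k\ge l}i_k^{-5}\le\sqrt{\delta_l/2}$.

Label the leaves in the natural way by binary words of length $Q_p$. Suppose the labels of $y,y'$ differ within the first $Q_l$ digits. Their ancestors then separate at some generation $k\le l$. Since $\operatorname{tr}G_{i_k}\ge\delta_k$,
$$\tfrac12\mathbb E(\eta(y)-\eta(y'))^2\ge\operatorname{tr}G_{i_k}-G_{i_k}(y,y')\ge(1-\varepsilon)\sum_{l'\ge l}W_{l'}. \tag{3.3}$$

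**Comparison.** Fix an integer $q_\varepsilon\ge1$ such that, for $q\ge q_\varepsilon$, the maximum of $2^q$ independent standard normals has mean at least $(1-\varepsilon)\sqrt{2q\log2}$. Put
$$q_l'=\lceil(1-4\varepsilon)A_l/\log2\rceil+q_\varepsilon,\qquad Q_l'=q_1'+\dots+q_l' .$$
For large $\bar\imath$, (3.2) gives $Q_l'\le Q_l$.

Attach an independent standard normal $g(\cdot)$ to each binary word, and define on the leaves
$$\eta'(y)=\sum_l\sqrt{(1-\varepsilon)W_l}\;g(\text{first }Q'_l\text{ digits of }y).$$
By (3.3), the increments of $\eta$ dominate those of $\eta'$. Apply Sudakov–Fernique, and then choose the successive blocks of digits greedily. This gives
$$M\ge\mathbb E\max\eta'\ge(1-C\varepsilon)\sum_l\sqrt{2A_lW_l}.$$
Together with (3.2), this proves Theorem 1. ∎

## 4. The tail of the free field maximum

### 4.1 Conventions

From now on assume (1.1), keep $H=1$, and let $n$ be large. Put
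$$L=\log n,\qquad\ell=\log L,\qquad\delta=L^{-10},\qquad\vartheta=1/L,\qquad\beta=\sqrt2/\sigma .$$
We write $X\lesssim Y$ if $X\le L^CY$ for an absolute constant $C$.

The definitions give $1/L\le\sigma^2\le2$, so $\beta\vartheta\to0$. Taking $z_j=1/(\sigma\sqrt{\lambda_j})$ shows that $\sigma S\ge1$.

Let $K=2^{i_0}$ be the largest power of two with $K^2\le\lambda_1$. Then $K\le\sqrt n$, and $\log K\gg\ell$ by (1.1). Let $\xi_i$ be independent centered Gaussian fields with covariances $\Gamma_i$, and set
$$\eta_i=\sum_{k\ge i}\xi_k,\qquad\varphi=\eta_{i_0},\qquad G=G_{i_0},\qquad V_i=\sum_{i_0\le k<i}w_k .$$
Thus $\eta_i$ has covariance $G_i$. By (2.2), and since the constant eigenfunction contributes at most $1/K\le\sigma^2$,
$$V_i\le\sigma^2(i\log2+2). \tag{4.1}$$

This bound is asymptotically attained at some scale. Let $k_*$ attain the maximum defining $\sigma$. From $\sigma^2\log2\le H_{k_*}\le k_*/\lambda_1$ we get $k_*\ge K$. Choose $i_*$ with $Lk_*\le2^{i_*}<2Lk_*$. Keeping only the eigenvalues $\lambda_1,\dots,\lambda_{k_*}$ gives $V_{i_*}\ge(1-1/K)H_{k_*}-1/L$. Since also $H_{k_*}\le1$, we conclude that
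$$V_{i_*}\sim\sigma^2i_*\log2,\qquad \sigma^{-2}\ge\log K. \tag{4.2}$$

Call a scale $i\ge i_0$ *active* if $w_i\ge\delta$. Since $w_i\le n2^{-i}$, active scales satisfy $i\le2L$, and the inactive $w_i$ sum to at most $3\delta L$. Active scales exist by (4.2). If $i+1$ is inactive, then $w_i\le2\delta$.

Call a family of at most $n^2$ centered Gaussian variables *negligible* if all its variances are at most $4\delta L$. With probability at least $1-e^{-L^6}$, all its members are at most $\vartheta$ in absolute value.

Lemma 3 and the usual packing argument give the following covering bound.

> **(Cov)** Let $i'$ be active, $i\ge i'$ and $L^{-7}\le r\le r'\le\sqrt\delta/3$. Then $B_{i'}(x,r')$ is covered by $\lesssim2^{i-i'}$ balls $B_i(\cdot,r)$, and $\mathcal X$ is covered by $\lesssim2^i$ such balls.

### 4.2 Steep tails

Say that a nonincreasing function $u\ge0$ is *$b$-steep below $\alpha$* if
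$$u(y+z)\le e^{-bz}u(y)\quad\text{whenever }z\ge0\text{ and }u(y)\le\alpha .$$
The *rate* of $u$ is the right derivative of $-\log u$. Let $\bar\Phi$ denote the standard normal tail.

**Lemma 4.** *Let $u(y)=\mathbb P(Y>y)$, where $Y$ is the maximum of a nondegenerate Gaussian vector with arbitrary means and with variances at most $v$. Let $b>0$.*

(a) *$u$ is $b$-steep below $\bar\Phi(b\sqrt v)$.*

(b) *Suppose $I=-\log u(y)\ge E\ge C$, and $u(y+z)\le e^{E-bz}u(y)$ for $z=\sqrt{EI}/b$. Then the rate of $u$ at $y$ is at least $b(1-2\sqrt{E/I})$.*

*Proof.* Put $q=\bar\Phi^{-1}\circ u$ and $\Psi=-\log\bar\Phi$. Gaussian isoperimetry gives $q'\ge v^{-1/2}$. Since $\Psi'(q)\ge q$, part (a) follows.

By Ehrhard's inequality [12], $q$ is concave. Also $\Psi''\le1$, and $\Psi'^2\ge\Psi$ wherever $\Psi\ge C$. The rate $\chi=\Psi'(q(y))q'(y)$ therefore satisfies
$$bz-E\le\Psi\big(q(y)+zq'(y)\big)-\Psi(q(y))\le z\chi+\frac{z^2\chi^2}{2I}.$$
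If $\chi\le b$, the last term is at most $E/2$. This proves (b). ∎

**Proposition 5.** *Uniformly over $a$ with $\mathbb P(\max\varphi>a)\le9/10$, and over $0\le z\le L^2$,*
$$\mathbb P(\max\varphi>a+z)\lesssim e^{-(1-o(1))\beta z}.$$

*Proof.* Fix $\varepsilon\in(0,1/10)$ and put $b_*=(1-\varepsilon)\beta$. We propagate steepness from fine scales to coarse ones.

**Levels.** Let $i_1$ be the first active scale. Let $i_{l+1}$ be the largest active scale in $(i_l,(1+\varepsilon/2)i_l]$ if there is one, and call this a *short step*. Otherwise let $i_{l+1}$ be the next active scale, and call this a *long step*. Stop at the last active scale $i_p$.

Then $i_{l+2}>(1+\varepsilon/2)i_l$. The fields $\varphi-\eta_{i_1}$ and $\eta_{i_p}$ are negligible. So is $\eta_{i_l}-\eta_{i_{l+1}}$ for every long step.

A *cell of level $l$* is a ball $B_{i_l}(x,\sqrt\delta/i_l)$. Let $u_l$ be the tail of the maximum of $\eta_{i_l}$ on such a cell. By transitivity it does not depend on $x$.

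Let $E=C_0\ell$, where $C_0$ is an absolute constant chosen below. Put $e_l=i_l\log2$ and
$$h_l=e_l-\tfrac12b_*^2V_{i_l}-\sum_{k=1}^l\sqrt{Ee_k}.$$
The sum is $o(e_l)$, because the $e_l$ grow geometrically and $e_1\gg\ell$. So (4.1) gives $\varepsilon e_l\le h_l\le e_l$.

**Claim.** *If $0<b\le b_*$ and $u_{l+1}$ is $b$-steep below $e^{-h_{l+1}}$, then $u_l$ is $b(1-2\sqrt{E/h_l})$-steep below $e^{-h_l}$.*

To prove this, write $i=i_{l+1}$, $u=u_{l+1}$, $h=h_{l+1}$ and $\rho=2^{i_{l+1}-i_l}$. Let $\xi=\eta_{i_l}-\eta_i$, let $w$ be its variance, and put $\alpha=\bar\Phi(b\sqrt w)$. Note that $\alpha\gtrsim e^{-b^2w/2}$.

Fix $y$ with $I=-\log u_l(y)\ge h_l$. If $I\ge3L$, Lemma 4(a) already shows that the rate at $y$ is at least $b$. So assume $I<3L$. All errors of size $e^{-L^6}$ below can then be absorbed.

Put $z=\sqrt{EI}/b$, so that $z\ge3\vartheta$. We will show that
$$u_l(y+z)\lesssim e^{-bz}u_l(y), \tag{4.3}$$
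with an implicit constant independent of $C_0$. For $C_0$ large, Lemma 4(b) then gives the Claim.

We have
$$I-\sqrt{EI}\ge h_l-\sqrt{Eh_l}\ge h-\log\rho+b^2w/2,$$
and therefore
$$u_l(y)\lesssim e^{-bz}\rho\,e^{-h}\alpha. \tag{4.4}$$

*A lower bound for $u_l$.* Let $D=B_{i_l}(x,\sqrt\delta/i_l)$. It contains every cell of level $l+1$ centered in $B_{i_l}(x,\sqrt\delta/(4L^2))$. By Lemma 3 and greedy selection, $D$ contains $k\gtrsim\rho$ such cells with $G_i\le\delta/2$ between any two of them.

Compare two fields on the union of these cells.

- The first is $\eta_{i_l}$ plus an independent $N(0,\delta)$ variable for each cell.
- The second uses an independent copy of $\eta_i$ on each cell, plus a common variable $g\sim N(0,w)$ and a common $N(0,\delta)$ variable.

Their variances agree, and the second has larger covariances. With $\bar y=y+2\vartheta$, Slepian's inequality gives
$$u_l(y)\ge\mathbb E\big[1-(1-u(\bar y-g))^k\big]-2e^{-L^6}. \tag{4.5}$$
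In particular,
$$\mathbb E\min\{1,\rho\,u(\bar y-g)\}\lesssim u_l(y). \tag{4.6}$$

*Long steps.* Restrict (4.6) to $g\ge0$. Both $u_l(y)$ and $e^{-bz}$ are smaller than every power of $1/L$. Hence $\rho u(\bar y)\lesssim u_l(y)$, and then (4.4) gives $u(\bar y)\le e^{-h}$. Since $\xi$ is negligible, (Cov) and the steepness of $u$ give
$$u_l(y+z)\lesssim\rho\,u(y+z-\vartheta)+e^{-L^6}\lesssim e^{-bz}u_l(y).$$

*Short steps.* Here $\rho^2\le e^{\varepsilon e_l}\le e^h$. Choose $y_1$ with $u(y_1)=1/\rho$. Let $Y$ have tail $u$ and be independent of $g$, and define
$$\mathcal A_s=\{g+Y>s,\ Y>y_1\}.$$
Then (4.6) says that $\rho\,\mathbb P(\mathcal A_{\bar y})\lesssim u_l(y)$.

Cover $D$ by $\lesssim\rho$ cells of level $l+1$, with centers $x_c$. The oscillations of $\xi$ within these cells are negligible. Put $\Omega=\{\max_c\xi(x_c)>\bar y-y_1\}$. Consider a cell on which $\eta_{i_l}$ exceeds $y+z$, and distinguish whether the maximum of $\eta_i$ on that cell exceeds $y_1$. This gives
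$$u_l(y+z)\lesssim\rho\,\mathbb P(\mathcal A_{y+z-\vartheta})+\mathbb P\big(\Omega,\ \max_D\eta_{i_l}>y+z\big)+e^{-L^6}. \tag{4.7}$$

Consider the first term. The function $s\mapsto\mathbb P(\mathcal A_s\mid g)$ is $b$-steep below $e^{-h}$, and $s\mapsto\mathbb P(\mathcal A_s\mid Y)$ is $b$-steep below $\alpha$. The events that these two functions exceed their respective thresholds at $s=\bar y$ are independent. So Markov's inequality gives
$$\mathbb P(\mathcal A_{y+z-\vartheta})\le2e^{-b(z-3\vartheta)}\mathbb P(\mathcal A_{\bar y})+\frac{\mathbb P(\mathcal A_{\bar y})^2}{e^{-h}\alpha}.$$
By (4.4), the first term of (4.7) is $\lesssim e^{-bz}u_l(y)$.

For the second term, note that
$$\mathbb P(\Omega)\lesssim\rho\,\mathbb P(g>\bar y-y_1)\le\rho^2\,\mathbb P(\mathcal A_{\bar y})\lesssim\rho\,u_l(y).$$
By Lemma 4(a), the function $s\mapsto\mathbb P(\max_D\eta_{i_l}>s\mid\eta_i)$ is $b$-steep below $\alpha$. It is independent of $\Omega$. Hence the second term is at most
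$$e^{-bz}u_l(y)+\mathbb P(\Omega)\,u_l(y)/\alpha .$$
By (4.4) and $\rho^2\le e^h$, this too is $\lesssim e^{-bz}u_l(y)$. This proves (4.3) and the Claim.

**Conclusion.** By Lemma 4(a), $u_p$ is $b_*$-steep below $1/3$. Also
$$\sum_l\sqrt{E/h_l}\le C_\varepsilon\sqrt{\ell/\log K}\to0 .$$
Iterating the Claim shows that $u_1$ is $(1-2\varepsilon)\beta$-steep below $e^{-h_1}$.

Now apply the argument for (4.5) to $\varphi$ on $\mathcal X$, using $k\gtrsim2^{i_1}$ cells of level $1$. The common variable $g$ is now negligible. The hypothesis on $a$ therefore gives
$$u_1(a+3\vartheta)\le3/k\lesssim2^{-i_1}.$$
Since $e_1-h_1\gg\ell$, it follows that $u_1(a+3\vartheta)\le e^{-h_1}$. For $z\ge4\vartheta$, (Cov) now yields
$$\mathbb P(\max\varphi>a+z)\lesssim2^{i_1}u_1(a+z-\vartheta)+e^{-L^6}\lesssim e^{-(1-2\varepsilon)\beta z}.$$
For smaller $z$ the final bound is trivial. The implicit constant does not depend on $\varepsilon$, so we may let $\varepsilon\to0$ slowly. ∎

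## 5. Proof of Theorem 2

### 5.1 A Poisson soup of trajectories

Let $\nu$ be $K$ times the law of the stationary chain killed at rate $K$. Take a Poisson process of trajectories with intensity $t\nu$. Let $U_t$ be the set of points that it does not visit, and put $F(t)=\mathbb P(U_t=\emptyset)$. Throughout this section, $a=\sqrt{2t}$.

For $A\subset\mathcal X$, the equilibrium measure $e_A\ge0$ is supported on $A$, and $\sum_yG(x,y)e_A(y)$ is the probability that the killed chain from $x$ hits $A$. Its total mass is $\operatorname{cap}A=\nu(\text{hit }A)$. We use two consequences.

- If $G(x,\cdot)\ge s>0$ on $A$ for some $x$, then $\operatorname{cap}A\le1/s$. In that case the kernel $G-s$ is positive semidefinite on $A$, by Cauchy–Schwarz against $e_A$.
- By the strong Markov property, $\nu(\text{hit both }A\text{ and }A')\le2\operatorname{cap}A\,\operatorname{cap}A'\,\max_{A\times A'}G$.

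The trajectories are the excursions from an extra vertex joined to all of $\mathcal X$. Let $\mathcal L_t(x)$ be $n$ times the total time they spend at $x$. The generalized second Ray–Knight theorem [13] states that
$$\mathcal L_t+\tfrac12\varphi^2\overset{\rm law}=\tfrac12(\varphi+a)^2,$$
with $\mathcal L_t$ and $\varphi$ independent on the left. Moreover, $\sqrt{2\mathcal L_t}$ is stochastically dominated by $(\varphi+a)_+$, by Lupu [17] and Zhai [21, Theorem 3.1]. It follows that, for any sets $A,A'$, possibly equal,
$$\mathbb P(U_t\text{ meets }A)\ge\mathbb P(\max_A\varphi>a), \tag{5.1}$$
$$\mathbb P(U_t\text{ meets both }A\text{ and }A')\lesssim\mathbb P\big(\max_A\varphi>a-\vartheta,\ \max_{A'}\varphi>a-\vartheta\big). \tag{5.2}$$
The first inequality is immediate from the domination. For the second, choose an unvisited point in each set. With conditional probability at least $c\vartheta^2$, the independent field has absolute value less than $\vartheta$ at both points. Now apply the identity in law and the symmetry of $\varphi$.

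### 5.2 Cells and neighbours

Put $h=\sqrt{\ell\log K}$, so that $\ell\ll h\ll\log K$. We have $w_{i_0}\le2/K$, and $V_{i+1}\le3V_i$ for $i>i_0$. Let $m$ be the first active scale with $V_m\ge\sigma^2h$. Inactive scales carry variance at most $3\delta L$, so (4.2) shows that $m$ exists, that $m<i_*$, and that
$$v:=V_m\in[\sigma^2h,\,4\sigma^2h].$$

Set $v'=v+\delta/2$, $i=m+\lceil3\log_2L\rceil$ and $r=\sqrt\delta/3$. Choose a maximal set $x_1,\dots,x_k$ with mutual $d_i$-distances greater than $r$. From now on the *cells* are the balls $D_c=B_i(x_c,r)$. They cover $\mathcal X$.

Lemma 3 gives $2^m\lesssim k\lesssim2^m$. Also $G(x_c,\cdot)\ge V_{m+1}-r^2\ge v'$ on $D_c$, so $\operatorname{cap}D_c\le1/v'$.

For $i'\le m$ and $\kappa>0$,
$$\#\{d:\ G_{i'}>\kappa\text{ somewhere on }D_c\times D_d\}\lesssim2^{m-i'}/\kappa. \tag{5.3}$$
Indeed, the corresponding balls $B_i(x_d,r/2)$ are disjoint and each has measure $\gtrsim2^{-m}$. They all lie in the set of Lemma 3(b), taken at scale $m$ with radius $2r$.

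Call $c,d$ *neighbours* if $G>v'$ somewhere on $D_c\times D_d$. Let $\mathcal N(c)$ be the set of neighbours of $c$. It contains $c$.

**Lemma 6.** *We have $|\mathcal N(c)|\lesssim1$, and the union of the cells in $\mathcal N(c)$ has capacity at most $3/v$.*

*Proof.* Since $G\le v+G_m$, the first assertion follows from (5.3).

Let $T=G-G_i$. We claim that $G(y,y')\ge v$ implies $T(y,y')\ge v/2$. This is clear if $G_i(y,y')\le v/2$, so suppose otherwise.

Put $f=v-(G-G_m)(y,\cdot)$, so that $f\ge0$ and $f(y)=0$. Let $P=2^iG_i$, a Markov operator. The operator $(\mathrm{Id}-P)(G-G_m)$ is positive semidefinite, with trace at most $2^{m-i}\le L^{-3}$. Hence $|f-Pf|\le L^{-3}$. By (2.3),
$$L^{-3}\ge Pf(y)\ge\tfrac v4Pf(y')\ge\tfrac v4\big(f(y')-L^{-3}\big).$$
Since $v\ge1/L$, this gives $f(y')\le v/2$. Thus $T(y,y')\ge(G-G_m)(y,y')\ge v/2$, as claimed.

By Cauchy–Schwarz, $T$ is $2$-Lipschitz for $d_i$ in each variable. So on every neighbouring cell,
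$$G(x_c,\cdot)\ge T(x_c,\cdot)\ge v/2-6r\ge v/3 .$$
The capacity bound follows. ∎

Let $I_c$ be the indicator that $U_t$ meets $D_c$. Define
$$p=\mathbb EI_c,\qquad N(t)=kp,\qquad\tilde p(a)=\mathbb P(\max_{D_c}\varphi>a),\qquad\tilde N(a)=k\tilde p(a).$$
By transitivity these do not depend on $c$. The next lemma is the counterpart of Proposition 5. Its density calculation is of the kind used in [6].

**Lemma 7.** *On the half-line where $\tilde N\ge e^{-5h}$, the rate of $\tilde N$ is at most $(1+o(1))\beta$, uniformly.*

*Proof.* Let $\zeta=\varphi-\eta_{i_*}$. Let $V=V_{i_*}$ be its variance, and let $\gamma$ be the $N(0,V)$ density. Let $x^*$ be the maximizer of $\varphi$ on $D_c$.

Fix $x\in D_c$. Condition on $\eta_{i_*}$ and on the component of $\zeta$ orthogonal to $\zeta(x)$. Covariances of $\zeta$ are at most $V$, so $\{x^*=x\}$ becomes an event $\{\zeta(x)>s_1\}$. Likewise, $\{\varphi(x)>a\}$ becomes $\{\zeta(x)>s_2\}$.

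The conditional contribution of $x$ to the density of the maximum at $a$ is $\gamma(s_2)1_{\{s_1\le s_2\}}$. This is at most
$$\gamma(s_1\vee s_2)=V^{-1}\int_{s_1\vee s_2}^\infty s\,\gamma(s)\,ds .$$
Averaging and summing over $x$, we find that the rate at $a$ is at most
$$V^{-1}\,\mathbb E\big[\max_{D_c}\zeta\ \big|\ \max_{D_c}\varphi>a\big].$$

By Jensen's inequality, the maximum of $q$ centered Gaussians with variances at most $V$, conditioned on an event of probability $\tilde p$, has mean at most $\sqrt{2V\log(q/\tilde p)}$. By (Cov), $D_c\subset B_m(x_c,r)$ is covered by $q\lesssim2^{i_*}/k$ balls $B_{i_*}(\cdot,r)$. Apply the Jensen bound separately to the values of $\zeta$ at the centers and to its oscillations within the balls. The rate is then at most
$$V^{-1}\Big(\sqrt{2V(i_*\log2+6h)}+C\sqrt{\delta L}\Big).$$
By (4.2), this equals $(1+o(1))\beta$. ∎

Call $t$ *admissible* if $N(t)\ge e^{-4h}$. Since $N(t)\le n^2e^{-t/2}$, admissible times satisfy $t\le5L$. At admissible times, (5.1), (5.2) and Lemma 7 give
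$$e^{-5h}\le\tilde N(a)\le N(t)\lesssim\tilde N(a). \tag{5.4}$$

### 5.3 Poisson approximation

To count clusters of uncovered cells, put
$$J_c=I_c\prod_{d\in\mathcal N(c),\ d<c}(1-I_d),\qquad\Lambda(t)=\sum_c\mathbb EJ_c .$$

**Lemma 8.** *At admissible times,*
$$|F-e^{-\Lambda}|\le N^2K^{-1/3},\qquad\Lambda\le N\lesssim\Lambda+N^2K^{-1/3}.$$

*Proof.* **Cells that are not neighbours.** For such $c,d$, apply (5.2). By Slepian's inequality, raising all covariances between $D_c$ and $D_d$ to $v'$ can only increase the probability that both maxima exceed $a-\vartheta$.

The resulting field consists of a common variable $g\sim N(0,v')$ plus independent fields with covariance $G-v'$ on the two cells. Let $f$ be the tail of the maximum of either independent field. Then $\tilde p(s)=\mathbb Ef(s-g)\ge f(s)/2$. By Lemma 7 and (5.4),
$$\mathbb EI_cI_d\lesssim\mathbb E\,\tilde p(a-\vartheta-g)^2\le\tilde p(a)^2\,\mathbb Ee^{4\beta(\vartheta+|g|)}\le e^{Ch}p^2. \tag{5.5}$$

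**Far cells.** Call $c,d$ *far* if $G\le K^{-1/2}$ on $D_c\times D_d$. The mean number $\theta$ of trajectories hitting both cells then satisfies $\theta\lesssim K^{-1/2}$.

Deleting these trajectories increases $I_c$ and $I_d$ and makes them independent. It increases each expectation by a factor of at most $e^\theta$, since with probability $e^{-\theta}$, independently of the remaining trajectories, nothing is deleted. Together with Harris' inequality, this gives
$$0\le\operatorname{Cov}(I_c,I_d)\le(e^{2\theta}-1)p^2\lesssim K^{-1/2}p^2. \tag{5.6}$$

**Telescoping.** Let $\mathcal M(c)$ consist of those $d$ that fail to be far from at least one member of $\mathcal N(c)$. It contains $\mathcal N(c)$ and all neighbours of its members. By (5.3) and Lemma 6, $|\mathcal M(c)|\lesssim kK^{-1/2}$.

Put $Z_c=\prod_{d\le c}(1-I_d)$ and $Z_c'=\prod_{d<c,\ d\notin\mathcal M(c)}(1-I_d)$. Then
$$|I_cZ_{c-1}-J_cZ_c'|\le\sum_{d\in\mathcal M(c)\setminus\mathcal N(c)}I_cI_d,\qquad|\mathbb EZ_c'-\mathbb EZ_{c-1}|\le|\mathcal M(c)|\,p .$$

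Let $A=\sum_{d\in\mathcal N(c)}I_d$ and $B=\sum_{d\notin\mathcal M(c)}I_d$. The variables $A\pm J_c$ and $B\pm Z_c'$ are nondecreasing functions of the indicators, and hence nonincreasing functions of the soup. Harris' inequality therefore gives $|\operatorname{Cov}(J_c,Z_c')|\le\operatorname{Cov}(A,B)$, as in Newman [19].

Combining these bounds with (5.5) and (5.6), and using $Z_{c-1}-Z_c=I_cZ_{c-1}$,
$$\big|\mathbb EZ_c-(1-\mathbb EJ_c)\,\mathbb EZ_{c-1}\big|\le kp^2K^{-1/2+o(1)}.$$
Iterate over $c$. Since $|\prod_c(1-\mathbb EJ_c)-e^{-\Lambda}|\le kp^2\lesssim N^2/K$, the first assertion follows.

Finally,
$$I_c\le\sum_{d\in\mathcal N(c)}J_d+\sum_{d\in\mathcal M(c)\setminus\mathcal N(c)}I_cI_d .$$
Indeed, if $I_c=1$ and the last sum vanishes, then the least $d\in\mathcal N(c)$ with $I_d=1$ has $J_d=1$. Summing over $c$ and using Lemma 6 and (5.5) gives the second assertion. ∎

### 5.4 From the soup to the chain

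**Lemma 9.** *Suppose $t\le5L$ and $N(t)\le\sqrt K$. There is a random time $T$ such that $T-t\to0$ in probability and $\mathbb P(\tau\le T)=F(t)+o(1)$.*

*Proof.* Start the chain from $\pi$, and put $s=10L/\lambda_1\lesssim K^{-2}$. Independently of the chain, and starting at time $0$, lay out a Poisson$(tK)$ number of time blocks. Give them independent exponential lengths of rate $K$, and separate them by gaps of length $s$. Let $T$ be the end of the last block.

The total block length has mean $t$ and variance $2t/K$. The total gap length has mean at most $tKs$. So $T-t\to0$ in probability.

At times at least $s/2$, all entries of the heat kernel are $1+O(n^{-4})$. With probability $1-o(1)$ there are at most $n^2$ blocks. On that event, the law of the paths in the blocks has density $1+o(1)$, uniformly, with respect to the law of the soup. It remains to show that the gaps rarely complete the covering.

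Given the paths in the blocks, a gap is a bridge between two endpoints $x,x'$. Each half of the bridge, read from its endpoint, has density at most $2$ relative to the chain. So the bridge hits $D_c$ with probability at most $2q_c(x)+2q_c(x')$, where $q_c(x)=\mathbb P_x(\text{hit }D_c\text{ by time }s)$.

In the soup, $I_c$ is a decreasing function, while the sum of $q_c$ over all endpoints is increasing. By Harris' inequality, the probability that some cell is left uncovered by the blocks and is hit by a gap is at most
$$o(1)+C\,N(t)\,tK\int q_c\,d\pi. \tag{5.7}$$

The operator $G-(\Delta+1/s)^{-1}$ is positive semidefinite, with trace at most $1/K+1/(s\lambda_1)\le v/2$. Thus $(\Delta+1/s)^{-1}(x_c,\cdot)\ge v/2$ on $D_c$. So $D_c$ has capacity at most $2/v$ for the chain killed at rate $1/s$, which gives $\int q_c\,d\pi\le2es/v$. The second term in (5.7) is therefore $\lesssim N(t)/K$, and it tends to zero. ∎

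### 5.5 Conclusion

The function $F$ is continuous and increases from $0$ to $1$. Choose $t_*$ with $F(t_*)=1/e$, and put $a_*=\sqrt{2t_*}$.

**The location of $t_*$.** We claim that
$$\tfrac12\le N(t_*)\lesssim1. \tag{5.8}$$
The lower bound follows from $1-F\le N$. Suppose $N(t_*)>L^{C_1}$ for a large absolute constant $C_1$, and choose $t>t_*$ with $N(t)=L^{C_1}$. Lemma 8 then gives $\Lambda(t)\ge2$ and $F(t)\le e^{-2}+o(1)$. This contradicts the monotonicity of $F$.

By (4.2), $S^2\ge\sigma^{-2}\ge\log K\to\infty$. So Theorem 1 gives $\tau/S^2\to1$ in probability. Applying Lemma 9 at $t_*$, we conclude that $t_*\sim S^2$.

**Estimates up to powers of $L$.** For $|y|\le h$ put
$$t(y)=t_*\exp(y\sigma S/t_*),\qquad\psi(y)=\log\Lambda(t(y)).$$
Since $\sigma/S\le\sigma^2\le1/\log K$, we have, uniformly on this range,
$$t(y)-t_*=(1+o(1))\,y\sigma S,\qquad\beta\big(\sqrt{2t(y)}-a_*\big)=(1+o(1))\,y .$$

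For $0\le y\le h$, Lemma 7 together with (5.1), (5.4) and (5.8) gives
$$N(t(y))\gtrsim e^{-(1+o(1))y},\qquad\tfrac12\le N(t(-y))\lesssim e^{(1+o(1))y}.$$
Thus all these times are admissible, and $N\le K^{o(1)}$ at each of them. At these times Lemma 8 gives
$$F=e^{-\Lambda}+O(K^{-1/4}),\qquad\Lambda\le N\lesssim\Lambda. \tag{5.9}$$

By (5.1), $\mathbb P(\max\varphi>a_*)\le1-1/e$, so Proposition 5 applies at $a_*$. For $0\le y\le h$ we have $\Lambda(t(y))\le N(t_*)\lesssim1$. Using (5.9), then (5.2) with $A=A'=\mathcal X$, and then Proposition 5,
$$\Lambda(t(y))\lesssim1-F(t(y))+K^{-1/4}\lesssim e^{-(1-o(1))y}.$$

Altogether,
$$\psi(y)\le-y+o(|y|)+C\ell\quad(|y|\le h),\qquad\psi(y)\ge-C\ell\quad(y\text{ bounded}). \tag{5.10}$$

**Convexity removes the errors.** The variable $J_c$ depends only on the trajectories that hit the cells in $\mathcal N(c)$. By Lemma 6, their number is Poisson with mean $t\kappa_c$, where $\kappa_c\le3/v$. Given their number, their law does not depend on $t$.

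Therefore $e^{3t/v}\Lambda(t)$ is a power series in $t$ with nonnegative coefficients, and its logarithm is a convex function of $\log t$. It follows that, for $|y|\le h$,
$$\psi''(y)\ge-\frac{3\,t''(y)}v\ge-\frac{4\sigma^2}v\ge-\frac4h .$$

Let $w=\sqrt{h\ell}$, so that $\ell\ll w\ll h$. For bounded $y$, Taylor's formula and (5.10) give, for both choices of sign,
$$\pm w\,\psi'(y)\le\psi(y\pm w)-\psi(y)+2w^2/h\le\mp w+o(w).$$
Hence $\psi'\to-1$ uniformly on compact sets.

By (5.9), $\psi(0)\to0$. So $\Lambda(t(y))\to e^{-y}$ and $F(t(y))\to\exp(-e^{-y})$ for every fixed $y$. Since $\sigma S\ge1$, Lemma 9 gives
$$\mathbb P(\tau\le t_*+y\,\sigma S)\longrightarrow\exp(-e^{-y}).$$
In particular $t_n=t_*+o(\sigma S)\sim S^2$. This proves Theorem 2. ∎

## References

1. D. Aldous, Threshold limits for cover times, *J. Theoret. Probab.* 4 (1991).
2. D. Aldous and J. Fill, *Reversible Markov Chains and Random Walks on Graphs*, unfinished monograph, 2002.
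3. D. Belius, Gumbel fluctuations for cover times in the discrete torus, *Probab. Theory Related Fields* 157 (2013).
4. N. Berestycki, J. Hermon and L. Teyssier, On the universality of fluctuations for the cover time, arXiv:2202.02255.
5. A. Bovier and I. Kurkova, Derrida's generalised random energy models 1 and 2, *Ann. Inst. H. Poincaré Probab. Statist.* 40 (2004).
6. V. Chernozhukov, D. Chetverikov and K. Kato, Comparison and anti-concentration bounds for maxima of Gaussian random vectors, *Probab. Theory Related Fields* 162 (2015).
7. A. Cortines, O. Louidor and S. Saglietti, A scaling limit for the cover time of the binary tree, *Adv. Math.* 391 (2021).
8. A. Dembo, Y. Peres, J. Rosen and O. Zeitouni, Cover times for Brownian motion and random walks in two dimensions, *Ann. of Math.* 160 (2004).
9. A. Dembo, J. Rosen and O. Zeitouni, Limit law for Brownian cover time of the two-dimensional torus, arXiv:2610.03555.
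10. J. Ding, Asymptotics of cover times via Gaussian free fields: bounded-degree graphs and general trees, *Ann. Probab.* 42 (2014).
11. J. Ding, J. R. Lee and Y. Peres, Cover times, blanket times, and majorizing measures, *Ann. of Math.* 175 (2012).
12. A. Ehrhard, Symétrisation dans l'espace de Gauss, *Math. Scand.* 53 (1983).
13. N. Eisenbaum, H. Kaspi, M. Marcus, J. Rosen and Z. Shi, A Ray–Knight theorem for symmetric Markov processes, *Ann. Probab.* 28 (2000).
14. J. Hermon, A spectral characterization for concentration of the cover time, arXiv:1809.00145.
15. D. Levin and Y. Peres, *Markov Chains and Mixing Times*, 2nd ed., AMS, 2017.
16. O. Louidor and S. Saglietti, A limit in law for the cover time and last visited vertex of wired planar domains, arXiv:2602.21277.
17. T. Lupu, From loop clusters and random interlacements to the free field, *Ann. Probab.* 44 (2016).
18. P. Matthews, Covering problems for Markov chains, *Ann. Probab.* 16 (1988).
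19. C. M. Newman, Normal fluctuations and the FKG inequalities, *Comm. Math. Phys.* 74 (1980).
20. A. Prata, PhD thesis, IMPA, 2012, as described in [4].
21. A. Zhai, Exponential concentration of cover times, *Electron. J. Probab.* 23 (2018); arXiv:1407.7617.
22. Y. Zhou, A limit law for the cover time of the two-dimensional discrete torus, arXiv:2610.01852.
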